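\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm, hyperref}
\usepackage[left=1in,top=1in,right=1in]{geometry}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}

\title{Linear thresholds for halfspaces in four dimensions \\ with applications to the post office problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that, for every $\epsilon>0$, any $n$ points in $\R^3$ can be preprocessed in $O(n^{1+\epsilon})$ time and space so that exact nearest neighbor queries take $O(\log n)$ time. Earlier structures with polylogarithmic query time need nearly quadratic space. As a consequence, a Euclidean minimum spanning tree of $n$ arbitrary points in $\R^3$ can be computed in $O(n^{1+\epsilon})$ time, improving on $O(n^{4/3})$.

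These results come from an unbalanced Zarankiewicz-type theorem for points and halfspaces in $\R^4$, whose bound is linear in the number of halfspaces. The same theorem shows that $m$ points and $n$ halfspaces in $\R^4$ with a $K_{s,t}$-free incidence graph have $O(m^{1+\epsilon}+n)$ incidences.
\end{abstract}

\section{Introduction}

The \textit{post office problem}~\cite{knuth} asks for a way to store $n$ points of $\R^d$ so that the one nearest to a query point can be found quickly. In the plane, point location in the Voronoi diagram solves it with linear space and logarithmic query time. In $\R^3$ the Voronoi diagram can have quadratic size. Accordingly, the structure of Chazelle~\cite{chazelle} uses $O(n^2)$ space for query time $O(\log^2 n)$, and that of Clarkson~\cite{clarkson} uses $O(n^{2+\epsilon})$ space for query time $O(\log n)$. Agarwal and Matou\v{s}ek~\cite{AM} obtained the following trade-off between the space $S$ and the query time $Q$:
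\begin{equation*}
    S\cdot Q^2 \leq O(n^{2+\epsilon}).
\end{equation*}
With near-linear space, this gives a query time of about $\sqrt{n}$. To our knowledge, these exponents have not been improved for general point sets, and it has been open whether near-linear space and polylogarithmic query time can be achieved together in $\R^3$. We show that they can.

\begin{theorem}\label{postoffice}
    For every $\epsilon>0$, any set of $n$ points in $\R^4$ can be preprocessed in $O(n^{1+\epsilon})$ time and space so that a point minimizing a query linear function is found in $O(\log n)$ time. In particular, the same bounds hold for exact nearest neighbor and farthest neighbor queries among $n$ points in $\R^3$.
\end{theorem}

Our algorithms are deterministic and run on the real RAM. The bounds hold in the worst case, with no assumption on the coordinates or the spread of the input. Hidden constants depend on $\epsilon$.

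\medskip

Our approach is taken from K\"odm\"on, Li, and Zeng~\cite{KLZ}. They introduced the \textit{linear threshold} of a forbidden subgraph, which is the exponent $\sigma$ beyond which a bipartite graph with parts of sizes $m$ and $n\geq m^\sigma$ has only $O(n)$ edges. They showed that forbidding a subdivision of $K_{s,t}$ gives a threshold below $2$, and they turned this into incidence bounds by space partitioning. We use their strategy, though not their theorems. After a suitable partition, points and halfspaces in $\R^4$ turn out to avoid a certain ordered subdivision of a path, and this brings the threshold arbitrarily close to $1$.

All halfspaces in this paper are closed. For a function $w$ on a finite point set $P$, we write $w(S)$ for the sum of $w$ over the points of $P$ in $S$. In the next two theorems, $P$ may contain repeated points.

\begin{theorem}\label{threshold}
    For every $\epsilon>0$ there is a constant $c\geq 1$ with the following property. Let $P$ be a set of $m$ points and $\cH$ a family of $n$ halfspaces in $\R^4$, and let $\Delta\geq 1$. Suppose that each $F\in\cH$ carries a weight function $w_F\colon P\to[0,1]$ vanishing outside $F$, and that $w_F(G)\leq\Delta$ for all distinct $F,G\in\cH$. Then
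    \begin{equation*}
        \sum_{F\in\cH} w_F(P) \leq c\left(m^{1+\epsilon}+\Delta n\right).
    \end{equation*}
\end{theorem}

Two features of this statement matter for us. A halfspace may contain any number of points to which it gives no weight, and the term $\Delta n$ carries no factor growing with $m$. The latter is the reason that $K$ is a constant in the next theorem, and hence that the query time in Theorem~\ref{postoffice} is logarithmic.

By the shallow cutting lemma of Matou\v{s}ek~\cite{shallow}, an $m$-point set in $\R^d$ has $O((m/k)^{\lfloor d/2\rfloor})$ subsets of size $O(k)$ such that every set of at most $k$ points cut off by a halfspace lies in one of them. Their total size is linear for $d\leq 3$, but is of order $m^2/k$ for $d=4$. We show that this loss almost disappears if a halfspace may use a bounded number of subsets.

\begin{theorem}\label{cover}
    For every $\epsilon>0$ there is an integer $K$ with the following property. For any set $P$ of $m$ points in $\R^4$ and any $k\geq 1$, there is a family $\cC$ of subsets of $P$, each of size at most $k$, such that
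    \begin{equation*}
        \sum_{S\in\cC}|S|\leq O(m^{1+\epsilon}),
    \end{equation*}
    and $F\cap P$ is covered by at most $K$ members of $\cC$ for every halfspace $F$ with $|F\cap P|\leq k$. For fixed $\epsilon$, the family and all these covers can be computed in time polynomial in $m$.
\end{theorem}

\medskip

Another long-standing question is whether \textit{Euclidean minimum spanning trees} can be computed in near-linear time in dimensions above two (Problem~5 in~\cite{topp}). For $\R^3$, Agarwal, Edelsbrunner, Schwarzkopf, and Welzl~\cite{AESW} gave an algorithm with expected running time $O((n\log n)^{4/3})$, and Chan and Zheng~\cite{CZ} removed the logarithmic factor. Theorem~\ref{postoffice} answers the question in three dimensions.

\begin{theorem}\label{mst}
    For every $\epsilon>0$, a Euclidean minimum spanning tree of any $n$ points in $\R^3$ can be computed in $O(n^{1+\epsilon})$ time.
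\end{theorem}

Chan and Har-Peled~\cite{CH} studied the \textit{Zarankiewicz problem} for $m$ points and $n$ halfspaces in $\R^d$, where a point is incident to each halfspace containing it. For incidence graphs avoiding a fixed complete bipartite graph, they proved the bound $O(m+n)$ when $d\leq 3$ and $O((mn)^{2/3}+m+n)$ when $d=4,5$. For $m=n$ they showed that the exponent $4/3$ is tight when $d=5$. We determine the exponent in the dimension in between.

\begin{theorem}\label{zarankiewicz}
    Fix integers $s,t\geq 1$ and a real number $\epsilon>0$. If $m$ points and $n$ halfspaces in $\R^4$ are such that no $s$ points lie in $t$ common halfspaces, then they have $O(m^{1+\epsilon}+n)$ incidences.
\end{theorem}

\medskip

We prove Theorem~\ref{threshold} in Section~\ref{sec_threshold} and derive Theorem~\ref{cover} from it in Section~\ref{sec_cover}. Section~\ref{sec_postoffice} gives the algorithms of Theorems~\ref{postoffice} and~\ref{mst}, and Section~\ref{sec_zarankiewicz} gives the short proof of Theorem~\ref{zarankiewicz}. Section~\ref{sec_remark} discusses the limits of these results.

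\section{Linear thresholds of halfspaces}\label{sec_threshold}

This section proves Theorem~\ref{threshold}. We partition $P\times\cH$ into blocks in which a certain path is forbidden, and then bound the weight of each block.

We begin with some reductions. Discard every $F$ with $w_F(P)\leq 12\Delta$, at a cost of at most $12\Delta n$. The remaining halfspaces cut off distinct subsets of $P$, so there are $O(m^4)$ of them. We also ignore points that lie in none of them. Enlarge the halfspaces slightly and then perturb everything without changing which points lie in which halfspaces. Writing $(x,y,z,h)$ for the coordinates of $\R^4$, we may thus assume that the points have distinct $x$-coordinates and that no bounding hyperplane is parallel to the $h$-axis. Upper and lower halfspaces can be treated separately, so we assume that all are lower. We identify each halfspace with the affine function
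\begin{equation*}
    F = h+\alpha(F)z+\beta(F)y+\gamma(F)x+\kappa(F)
\end{equation*}
for which $p\in F$ means $F(p)\leq 0$. By the perturbation, we may assume that the numbers $\alpha(F)$ are distinct. We use the same notation for the coefficients of other functions of this form.

Each halfspace $F$ gets two \textit{anchors} $a_F^0,a_F^1\in\R^4$. Order $P$ by $x$-coordinate and take the shortest initial segment whose $w_F$-weight exceeds $5\Delta$. This weight is at most $6\Delta$. By the centerpoint theorem (see~\cite{lectures}), the convex hull of the points of positive weight in this segment contains a point $a_F^0$ such that every halfspace containing $a_F^0$ contains at least a fifth of the segment's weight. Define $a_F^1$ likewise from a final segment. Since $w_F(G)\leq\Delta$ for $G\neq F$,
\begin{equation}\label{eq:private}
    \text{the anchors of $F$ lie in $F$ and in no other member of $\cH$.}
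\end{equation}
Each point $p$ also gets two \textit{anchors} $E_p^0,E_p^1\in\cH$, namely the halfspaces containing $p$ with the smallest and the largest $\alpha$. A pair $(p,F)\in P\times\cH$, incident or not, is \textit{spanned} if
\begin{equation}\label{eq:spanned}
    x(a_F^0)<x(p)<x(a_F^1)\qquad\text{and}\qquad \alpha(E_p^0)<\alpha(F)<\alpha(E_p^1).
\end{equation}
Give the pair $(p,F)$ the weight $w_F(p)$. The pairs that are not spanned have total weight at most $12\Delta n+2m$.

A \textit{block} is a product $X\times\cF$ with $X\subset P$ and $\cF\subset\cH$. Let $L$ be a constant to be chosen later, and put $r=\lfloor m^{1/L}\rfloor+1$. The first lemma is the standard decomposition behind range trees of constant depth~\cite{BM}. It copies each point many times, but each halfspace only a bounded number of times.

\begin{lemma}\label{split}
    Let $X\times\cF$ be a block, and let $f\colon X\to\R$ and $g\colon\cF\to\R$. Then $X\times\cF$ can be partitioned into blocks, on each of which the truth value of $f(p)<g(F)$ is constant, so that every halfspace is used in at most $3L$ blocks and every point in at most $rL$ blocks.
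\end{lemma}

\begin{proof}
    Label the points of $X$ by $0,1,\dots,|X|-1$ in nondecreasing order of $f$, and label $F$ by the number of points with $f(p)<g(F)$. Then $f(p)<g(F)$ if and only if $p$ has a smaller label than $F$. Write all labels with $L$ digits in base $r$. For a string $u$ of fewer than $L$ digits and a digit $j$, consider the halfspaces whose labels begin with $uj$. They form one block with the points whose labels begin with $uj'$ for some $j'<j$, and another block with those for $j'>j$. Finally, form one block for the pairs with each common label. These blocks partition $X\times\cF$. A halfspace is used at most $2L+1$ times and a point at most $(r-1)L+1$ times.
\end{proof}

A \textit{round} consists of applying Lemma~\ref{split} to every current block, with functions $f,g$ that may depend on the block. Taking $f$ or $g$ constant, a round can also decide any property of $F$ alone or of $p$ alone.

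For a spanned pair $(p,F)$, let $a$ be the point of the segment $a_F^0a_F^1$ with $x(a)=x(p)$, and let $E$ be the convex combination of $E_p^0$ and $E_p^1$ with $\alpha(E)=\alpha(F)$. Define
\begin{equation*}
    D(p,F)=y(p)-y(a),\qquad D^*(p,F)=\beta(F)-\beta(E).
\end{equation*}
Thus the sign of $D(p,F)$ tells whether $p$ is above or below the line through the anchors of $F$, after projecting to the $(x,y)$-plane. A block is \textit{one-sided} if all its pairs are spanned and the numbers $D(p,F)$ and $D^*(p,F)$, over all its pairs with $p\notin F$, are all negative or all positive.

For arbitrary points and lines in the plane, a bounded number of rounds cannot decide which points are above which lines. The next lemma shows that for these particular points and lines it can.

\begin{lemma}\label{onesided}
    Every block of spanned pairs can be partitioned into one-sided blocks in eleven rounds.
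\end{lemma}

\begin{proof}
    Let $X\times\cF$ be the block. Taking extrema over $F\in\cF$ and $p\in X$, put
    \begin{equation*}
        x_0=\max x(a_F^0),\quad x_1=\min x(a_F^1),\quad \alpha_0=\max\alpha(E_p^0),\quad \alpha_1=\min\alpha(E_p^1).
    \end{equation*}
    For $j\in\{0,1\}$, take the point of the segment $a_F^0a_F^1$ with $x=x_j$, and increase its $h$-coordinate until $F$ vanishes there. Call the result $b_F^j$. For $i\in\{0,1\}$, take the convex combination of $E_p^0$ and $E_p^1$ with $\alpha=\alpha_i$, and add the nonnegative constant that makes it vanish at $p$. Call the result $\ell_p^i$. By \eqref{eq:spanned}, the anchors of $p$ do not belong to $\cF$. Hence \eqref{eq:private} gives
    \begin{equation*}
        \phi_{ij}(p,F):=\ell_p^i(b_F^j)>0\qquad\text{for all $p\in X$, $F\in\cF$, and $i,j\in\{0,1\}$.}
    \end{equation*}

    Write $x(p)=\tau_0x_0+\tau_1x_1$ and $\alpha(F)=\sigma_0\alpha_0+\sigma_1\alpha_1$ as convex combinations. All four coefficients are positive, the $\tau_j$ depend only on $p$, and the $\sigma_i$ depend only on $F$. Put $b=\sum_j\tau_jb_F^j$ and $\ell=\sum_i\sigma_i\ell_p^i$. The function $F-\ell$ depends only on $(x,y)$, and its coefficient of $y$ is $D^*=D^*(p,F)$. The points $p$ and $b$ have the same $x$-coordinate, and $y(p)-y(b)$ equals $D=D(p,F)$. Since $F(b)=\ell(p)=0$, we obtain the identity
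    \begin{equation}\label{eq:identity}
        DD^*=(F-\ell)(p)-(F-\ell)(b)=F(p)+\sum_{i,j}\sigma_i\tau_j\phi_{ij}(p,F).
    \end{equation}
    In particular, $D$ and $D^*$ are nonzero and of the same sign whenever $p\notin F$. It remains to decide this sign.

    Abbreviate $\beta_i(p)=\beta(\ell_p^i)$ and $y_j(F)=y(b_F^j)$. Fix $i,j$ and write $\phi=\phi_{ij}$. Then $\phi(p,F)$ is the sum of $\beta_i(p)y_j(F)$, a function of $p$, and a function of $F$. For each $p$, choose $F_p\in\cF$ minimizing $\phi(p,F)$. For all $p,q\in X$ and $F\in\cF$ we have
    \begin{align*}
        \phi(p,F)&=\big(\beta_i(p)-\beta_i(q)\big)\big(y_j(F)-y_j(F_q)\big)+\phi(p,F_q)+\big(\phi(q,F)-\phi(q,F_q)\big)\\
        &\geq\big(\beta_i(p)-\beta_i(q)\big)\big(y_j(F)-y_j(F_q)\big).
    \end{align*}
    Spend one round on the test $y_j(F_p)<y_j(F)$. In a block where the test is true, let $q$ be a point of the block minimizing $\beta_i$. In a block where it is false, let $q$ maximize $\beta_i$. In both cases the last product is nonnegative throughout the block. We do this for all four pairs $(i,j)$. After these four rounds, each block has constants $\beta_{ij},y_{ij}$ such that all its pairs satisfy
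    \begin{equation*}
        \phi_{ij}(p,F)\geq|\beta_i(p)-\beta_{ij}|\cdot|y_j(F)-y_{ij}|.
    \end{equation*}

    Spend four more rounds deciding, for each $i$, which of $\beta_{i0},\beta_{i1}$ is nearer to $\beta_i(p)$, and for each $j$, which of $y_{0j},y_{1j}$ is nearer to $y_j(F)$. Ties are broken arbitrarily. In a resulting block, call the nearer values $\bar\beta_i$ and $\bar y_j$, and put
    \begin{equation*}
        e_j=y_j(F)-\bar y_j,\qquad A=\sum_j\tau_j|e_j|,\qquad B=\sum_i\sigma_i|\beta_i(p)-\bar\beta_i|.
    \end{equation*}
    Now $\phi_{ij}(p,F)\geq|\beta_i(p)-\bar\beta_i|\cdot|e_j|$, so \eqref{eq:identity} yields
    \begin{equation}\label{eq:margin}
        DD^*>AB\qquad\text{whenever $p\notin F$.}
    \end{equation}

    Let $Y=y(p)-\sum_j\tau_j\bar y_j$, a function of $p$, and $Y^*=\beta(F)-\sum_i\sigma_i\bar\beta_i$, a function of $F$. Then $Y=D+\sum_j\tau_je_j$ and $|D^*-Y^*|\leq B$. Spend the ninth round deciding whether $Y^*\leq 0$. Suppose that $Y^*\leq 0$ and $p\notin F$, and write $e^+=\max(e,0)$. If $D>0$, then $0<D^*\leq B$, so \eqref{eq:margin} gives $D>A$, and
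    \begin{equation*}
        Y>\sum_j\tau_j(|e_j|+e_j)=2\sum_j\tau_je_j^+\geq 2\max_j\tau_je_j^+.
    \end{equation*}
    If $D<0$, then $Y<\sum_j\tau_je_j\leq 2\max_j\tau_je_j^+$. Therefore $D>0$ if and only if $Y/(2\tau_j)>e_j^+$ for both $j$. Each of these two tests compares a function of $p$ with a function of $F$, so two more rounds decide the sign. When $Y^*>0$, the same argument with signs reversed shows that $D<0$ if and only if $-Y/(2\tau_j)>(-e_j)^+$ for both $j$.
\end{proof}

We now exhibit the forbidden path. Its crossing pattern resembles the ``order claim'' for visibility on terrains~\cite{BKM}.

\begin{lemma}\label{path}
    Let $X\times\cF$ be a one-sided block. There are no $F_1,F_2,F_3,F_4\in\cF$ with $\alpha(F_1)<\dots<\alpha(F_4)$ and $u,u',v,q,q'\in X$ satisfying all of the following:
    \begin{itemize}
        \item[(i)] $u\in F_1\cap F_3$, \ $u'\in F_2\cap F_4$, \ $v\in F_1\cap F_4$, \ $q\in F_2$, \ and $q'\in F_3$.
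        \item[(ii)] $u\notin F_2$, \ $u'\notin F_3$, \ $v\notin F_3$, \ $q\notin F_1\cup F_3$, \ and $q'\notin F_2\cup F_4$.
        \item[(iii)] $x(q)$ lies between $x(u)$ and $x(v)$, and $x(q')$ lies between $x(u')$ and $x(v)$.
        \item[(iv)] Neither anchor of $q$ contains $u$ or $v$, and neither anchor of $q'$ contains $u'$ or $v$.
    \end{itemize}
\end{lemma}

\begin{proof}
    Suppose otherwise. Reflecting $y$ if necessary, assume that $D$ and $D^*$ are negative on non-incident pairs. Write $t_i=\alpha(F_i)$. For $i<j<k$, consider the second divided difference
    \begin{equation*}
        \Lambda_{ijk}=\frac{F_i}{(t_j-t_i)(t_k-t_i)}-\frac{F_j}{(t_j-t_i)(t_k-t_j)}+\frac{F_k}{(t_k-t_i)(t_k-t_j)}.
    \end{equation*}
    The terms in $h$ and $z$ cancel, so $\Lambda_{ijk}$ is an affine function of $(x,y)$. From now on we view all points in the $(x,y)$-plane.

    We claim that $\Lambda_{123}(v)>0$. By (i), (ii), and \eqref{eq:private}, the function $\Lambda_{123}$ is negative at $u$ and positive at $q$ and at both anchors of $F_2$. It therefore suffices to show that the segment $uv$ meets the convex hull $T$ of these last three points.

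    Let $o$ be the point of the segment $uv$ with $x(o)=x(q)$. Let $E$ be the convex combination of the anchors of $q$ with $\alpha(E)=t_1$. Then $F_1-E$ is an affine function of $(x,y)$ whose coefficient of $y$ is $D^*(q,F_1)<0$. It is positive at $q$. By (i) and (iv) it is negative at $u$ and $v$, and hence at $o$. So $o$ lies above $q$. On the other hand, $u$ lies below the segment $a_{F_2}^0a_{F_2}^1$ because $D(u,F_2)<0$, and the $x$-range of this segment contains that of $uv$. Thus either the segment $uo$ meets $a_{F_2}^0a_{F_2}^1$, or $o$ lies vertically between $q$ and $a_{F_2}^0a_{F_2}^1$. In both cases $uv$ meets $T$, proving the claim.

    The same argument, with $(F_4,F_3,F_2,u',q')$ in place of $(F_1,F_2,F_3,u,q)$, gives $\Lambda_{234}(v)>0$. Divided differences satisfy
    \begin{equation*}
        (t_4-t_1)\Lambda_{134}=(t_2-t_1)\Lambda_{123}+(t_4-t_2)\Lambda_{234},
    \end{equation*}
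    so $\Lambda_{134}(v)>0$. But $v\in F_1\cap F_4$ and $v\notin F_3$ give $\Lambda_{134}(v)<0$, a contradiction.
\end{proof}

The next proposition turns Lemma~\ref{path} into a count. Here $H$ denotes the binary entropy function.

\begin{proposition}\label{count}
    Let $0<\lambda<1/4$, $C=\lceil 600/\lambda\rceil$, and $\theta=\lambda/(1700C)$. Let $X\times\cF$ be a one-sided block, and let $Z_1,\dots,Z_C\subset X$ be sets, called \textit{zones}, whose $x$-ranges are disjoint and increasing. Suppose that for all $F\in\cF$ and $1\leq i\leq C$ there is a probability measure $\mu_{F,i}$ on $Z_i\cap F$ that gives mass at most $\omega$ to every point and at most $\theta$ to every $G\in\cH\setminus\{F\}$. Then
    \begin{equation*}
        |\cF|\leq 2\omega\cdot|Z_1\cup\dots\cup Z_C|\cdot(2|\cF|)^{H(2\lambda)}.
    \end{equation*}
\end{proposition}

\begin{proof}
    Put $\mu_F=\frac1C\sum_i\mu_{F,i}$. The main step shows that two groups of halfspaces separated by $\alpha$ put their mass on mostly different points.

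    \begin{claim}\label{claim_split}
        Let $\cF_0,\cF_1\subset\cF$ satisfy $\alpha(F)<\alpha(G)$ for all $F\in\cF_0$ and $G\in\cF_1$, and put $W_j(p)=\sum_{F\in\cF_j}\mu_F(p)$. Then $\sum_p\min(W_0(p),W_1(p))\leq\lambda(|\cF_0|+|\cF_1|)$.
    \end{claim}

    Suppose that the claim fails. Form a weighted bipartite multigraph on $\cF_0\sqcup\cF_1$ with an edge $(F,p,G)$, labeled $p$, of weight
    \begin{equation*}
        \frac{\mu_F(p)\mu_G(p)}{\max(W_0(p),W_1(p))}
    \end{equation*}
    whenever the numerator is positive. The total weight is $\sum_p\min(W_0(p),W_1(p))$. At any vertex $F$, on either side, the edges labeled $p$ weigh at most $\mu_F(p)$. Repeatedly delete vertices of weighted degree at most $\lambda$. By our supposition, a nonempty graph remains. Random edges will be chosen in this graph with probability proportional to weight. Then
    \begin{equation}\label{eq:label}
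        \text{a random edge at a vertex $F$ has label $p$ with probability at most $\mu_F(p)/\lambda$.}
    \end{equation}

    Choose a random edge $e=(F_1,v,F_4)$. Given $e$, independently choose a random edge $e'=(F_1,u,F_3)$ at $F_1$ and a random edge $e''=(F_2,u',F_4)$ at $F_4$. Then choose a set $Q$ consisting of one sample from each of $\mu_{F_2,1},\dots,\mu_{F_2,C}$, and a set $Q'$ in the same way from $F_3$. Note that $e$ and $e'$ are independent and identically distributed given $F_1$, and so are $e$ and $e''$ given $F_4$.

    For independent identically distributed real variables $\xi$ and $\xi'$, the event $\Pr(\xi'\leq\xi\mid\xi)\leq 1/4$ has probability at most $1/4$. So, with probability at least $1/2$, the edge $e$ is such that each of the events $\alpha(F_3)\leq\alpha(F_4)$ and $\alpha(F_2)\geq\alpha(F_1)$ has conditional probability more than $1/4$. Hence
    \begin{equation}\label{eq:order}
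        \Pr\big(\alpha(F_1)\leq\alpha(F_2)<\alpha(F_3)\leq\alpha(F_4)\big)\geq 1/32.
    \end{equation}

    We now bound several bad events, using \eqref{eq:label} and the fact that anchors of points of $X$ do not belong to $\cF$.
    \begin{itemize}
        \item[(a)] We have $u\in F_4$ or $u'\in F_1$. Conditioning on $e$, this has probability at most $2\theta/\lambda$. Outside this event, $F_3\neq F_4$ and $F_2\neq F_1$.
        \item[(b)] The zone of $u$ or of $u'$ is equal or adjacent to the zone of $v$. Conditioning on $e$, this has probability at most $6/(C\lambda)$.
        \item[(c)] The point $v$ lies in $F_3$ or in an anchor of a point of $Q\cup Q'$. Given $(e',Q')$, the edge $e$ is a random edge at $F_1$. Given $(e'',Q)$, it is a random edge at $F_4$. So this has probability at most $(4C+1)\theta/\lambda$.
        \item[(d)] We have $F_2\neq F_1$, and $u$ lies in $F_2$ or in an anchor of a point of $Q$. Conditioning on $(e,e'',Q)$, this has probability at most $(2C+1)\theta/\lambda$. The same bound holds for the event that $F_3\neq F_4$ and $u'$ lies in $F_3$ or in an anchor of a point of $Q'$.
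        \item[(e)] We have $F_2\neq F_1$, and $Q$ meets $F_1\cup F_3$. Conditioning on the three edges, this has probability at most $2C\theta$. The same bound holds for the event that $F_3\neq F_4$ and $Q'$ meets $F_2\cup F_4$.
    \end{itemize}
    These probabilities sum to at most $6/(C\lambda)+17C\theta/\lambda\leq 1/50$. So some outcome satisfies the event in \eqref{eq:order} and avoids all bad events. Take $q\in Q$ from a zone strictly between those of $u$ and $v$, and $q'\in Q'$ from a zone strictly between those of $u'$ and $v$. This contradicts Lemma~\ref{path} and proves the claim.

    \medskip

    Place the members of $\cF$, in order of $\alpha$, at distinct leaves of a complete binary tree of depth $d=\lceil\log_2|\cF|\rceil$. For a point $p$ and an internal node, call a child \textit{$p$-light} if it has the smaller sum of $\mu_F(p)$ over the halfspaces $F$ below it, with ties going to the left child. Let $\nu(p,F)$ be the number of $p$-light nodes on the path from the root to $F$. Summing Claim~\ref{claim_split} over all internal nodes gives
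    \begin{equation*}
        \sum_{p,F}\mu_F(p)\,\nu(p,F)\leq\lambda d|\cF|.
    \end{equation*}
    Since $\sum_{p,F}\mu_F(p)=|\cF|$, the pairs with $\nu(p,F)\leq 2\lambda d$ have total mass at least $|\cF|/2$. For fixed $p$, a leaf is determined by the set of levels at which its path is $p$-light. Hence $p$ belongs to at most $\sum_{i\leq 2\lambda d}\binom{d}{i}\leq 2^{dH(2\lambda)}$ such pairs, each of mass at most $\omega$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{threshold}]
    We may assume $m\geq 2$. Put $\delta=\epsilon/4$, and choose $0<\lambda<1/4$ with $4H(2\lambda)\leq\delta$. Take $C$ and $\theta$ from Proposition~\ref{count}, and put $L=\lceil 2C/\delta\rceil$ and $M=(2C)^L$. Then $r^{2C}$ and $r^{15}$ are $O(m^\delta)$. Since there are $O(m^4)$ halfspaces, the factor $(2|\cF|)^{H(2\lambda)}$ in Proposition~\ref{count} is $O(m^\delta)$ as well. We first show that every one-sided block $X\times\cF$ satisfies
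    \begin{equation}\label{eq:block}
        \sum_{F\in\cF}w_F(X)\leq\frac{2M\Delta}{\theta}|\cF|+O\left(m^{2\delta}\log m\right)|X|.
    \end{equation}

    The first term accounts for the halfspaces with $w_F(X)\leq 2M\Delta/\theta$. For any other $F$, let $W$ be the power of two with $W\leq w_F(X)<2W$. Then $W/M>\Delta/\theta>1$, and $W$ takes $O(\log m)$ values.

    Place the points of $X$, in order of $x$, at distinct leaves of a complete $r$-ary tree of depth $L$. Start at the root, and keep moving to a child that holds at least a $1/(2C)$ fraction of the $w_F$-weight of the current node. We cannot reach a leaf, as it would have weight at least $W/M>1$. So we stop at an internal node, of weight $W'\geq 2CW/M$, whose children all have weight less than $W'/(2C)$. Greedily grouping consecutive children, we obtain $C$ zones with weights between $W'/(2C)$ and $W'/C$. Let $\mu_{F,i}$ be the restriction of $w_F$ to the $i$-th zone, normalized to total mass one. Each zone has weight at least $W/M$, so $\mu_{F,i}$ gives mass at most $M/W$ to every point and at most $\Delta M/W\leq\theta$ to every other halfspace.

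    Group these halfspaces into classes according to $W$ and the sequence of zones. By Proposition~\ref{count}, a class whose zones have union $Z$ has $O(m^\delta|Z|/W)$ members, so it contributes $O(m^\delta|Z|)$ to the left side of \eqref{eq:block}. A point lies below $L$ internal nodes, and each node admits at most $r^{2C}$ sequences of zones. Hence each point lies in $Z$ for $O(m^\delta\log m)$ classes. This proves \eqref{eq:block}.

    Now start from $P\times\cH$. Spend four rounds on the inequalities in \eqref{eq:spanned}, and discard the blocks of pairs that are not spanned. By Lemma~\ref{onesided}, eleven more rounds leave only one-sided blocks. Each halfspace is used in at most $(3L)^{15}=O(1)$ of them, and each point in at most $(rL)^{15}=O(m^\delta)$. Summing \eqref{eq:block} and adding the discarded weight, we conclude that the total weight is $O(\Delta n+m^{1+3\delta}\log m)$, with a constant depending only on $\epsilon$.
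\end{proof}

\section{Covering halfspaces via linear thresholds}\label{sec_cover}

We build the family in Theorem~\ref{cover} greedily. Whenever the uncovered part of a halfspace cannot be mostly covered by a few existing sets, we add this part as a new set. Theorem~\ref{threshold} will show that this happens rarely. Covering sets have been obtained from maximal packings before (see e.g.~\cite{DGM}), and the use of nets in the lemma below goes back to Br\"onnimann and Goodrich~\cite{BG}.

We need two standard facts about a set system of VC-dimension at most $v$ on a finite ground set.
\begin{itemize}
    \item The \textit{net theorem} (\cite{HW}, see also~\cite{lectures}): for every probability measure on the ground set and every $\tau>0$, some set of size bounded in terms of $v$ and $\tau$ meets all members of measure at least $\tau$.
    \item The \textit{packing lemma}~\cite{haussler}: if the ground set has at most $d$ elements and any two members differ in at least $t$ elements, where $1\leq t\leq d$, then there are $O((d/t)^v)$ members. Halfspaces in $\R^4$ have $v=5$.
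\end{itemize}
We call a subset of $P$ \textit{$b$-simple} if it is the intersection of $P$ with a Boolean combination of at most $b$ halfspaces.

\begin{lemma}\label{duality}
    For all $b$ and $\tau>0$ there is an integer $K(b,\tau)\geq 1$ with the following property. If $\cC$ is a family of $b$-simple sets, $R\subset P$, and $d'\geq 1$, then at least one of the following holds:
    \begin{itemize}
        \item[(i)] At most $K(b,\tau)$ members of $\cC$ cover all but at most $d'$ points of $R$.
        \item[(ii)] There is a function $w\colon P\to[0,1]$ vanishing outside $R$ with $w(R)=d'$ and $w(S)\leq\tau d'$ for every $S\in\cC$.
    \end{itemize}
\end{lemma}

\begin{proof}
    We may assume $|R|>d'$. Then the functions $w\colon P\to[0,1]$ vanishing outside $R$ with $w(R)=d'$ form a nonempty compact convex set. Suppose that (ii) fails. By the minimax theorem, there is a random member $S$ of $\cC$ such that $\sum_pw(p)\Pr(p\in S)>\tau d'$ for every such $w$. Hence fewer than $d'$ points of $R$ have $\Pr(p\in S)\leq\tau$, since otherwise some $w$ is supported on them.

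    Consider the sets $\{S\in\cC:p\in S\}$, for $p\in P$, on the ground set $\cC$. Any $v$ members of $\cC$ divide $P$ into $O((bv)^4)$ classes, so this system has VC-dimension bounded in terms of $b$. The net theorem gives a bounded number of members of $\cC$ covering every $p$ with $\Pr(p\in S)>\tau$. This is (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cover}]
    Put $\eta=\epsilon/7$. Let $c$ be the constant of Theorem~\ref{threshold} for the exponent $\eta$, and put $\rho=1/(6c)$. Choose one halfspace for each subset of $P$ of size at most $k$ that can be cut off by a halfspace. This gives a family $\cH$ of $O(m^4)$ halfspaces. Let
    \begin{equation*}
        d_j=\max\left(m^{1-j\eta},1/\rho\right)\qquad\text{for $0\leq j\leq J:=\lceil 1/\eta\rceil$.}
    \end{equation*}

    The construction has $J$ stages. After $j$ stages we have a family $\cC$, and at most $K_j$ of its members are \textit{assigned} to each $F\in\cH$. The points of $F\cap P$ outside these members form the \textit{residue} of $F$. We maintain that every residue has at most $d_j$ points, and that all residues and all members of $\cC$ are $b_j$-simple. Here $K_j$ and $b_j$ depend only on $j$ and $\epsilon$. Initially $\cC$ is empty, $K_0=0$, and $b_0=1$.

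    For the next stage, put $d=d_j$, $d'=d_{j+1}$, and $\tau=\rho/(K_j+1)$, and note that $1\leq d/d'\leq m^\eta$. Process the halfspaces one at a time. Let $R$ be the residue of the current halfspace $F$ at the start of the stage. If at most $K(b_j,\tau)$ members of the current family $\cC$ cover all but at most $d'$ points of $R$, assign them to $F$. Otherwise add $R$ to $\cC$ and assign it to $F$. The conditions are maintained with $K_{j+1}=K_j+K(b_j,\tau)$ and $b_{j+1}=b_j(1+K(b_j,\tau))$.

    \begin{claim}\label{claim_stage}
        The sets added in one stage have total size $O(m^{1+7\eta})$.
    \end{claim}

    Let $R_1,\dots,R_n$ be the added sets in order, and let $F_1,\dots,F_n$ be their halfspaces. By Lemma~\ref{duality}, there is a function $w_i\colon P\to[0,1]$ supported on $R_i$, of total weight $d'$, that gives weight at most $\tau d'$ to each set from an earlier stage and to each of $R_1,\dots,R_{i-1}$. Since $F_l\cap P$ is covered by $R_l$ and at most $K_j$ sets from earlier stages,
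    \begin{equation}\label{eq:overlap}
        w_i(F_l)\leq\rho d'\quad\text{for $l<i$,}\qquad\qquad w_i(F_l)\leq\rho d'+w_i(R_l)\quad\text{for $l>i$.}
    \end{equation}

    Say that $l$ \textit{overloads} $i$ if $i<l$ and $w_i(R_l)>2\rho d'$. Suppose that $l$ overloads both $i$ and $i'$, where $i<i'$. Then \eqref{eq:overlap} gives $w_{i'}(R_l\setminus F_i)>\rho d'$, so more than $\rho d'$ points of $R_l$ lie in $F_{i'}$ but not in $F_i$. By the packing lemma on the ground set $R_l$, each $l$ overloads only $O((d/(\rho d'))^5)=O(m^{5\eta})$ indices. Hence there is a set $I$ of $\Omega(n/m^{5\eta})$ indices, none of which overloads another.

    By \eqref{eq:overlap}, we have $w_i(F_l)\leq 3\rho d'$ for all distinct $i,l\in I$. Theorem~\ref{threshold} with $\Delta=3\rho d'\geq 1$ gives
    \begin{equation*}
        d'|I|\leq c\left(m^{1+\eta}+3\rho d'|I|\right)=cm^{1+\eta}+\tfrac12d'|I|.
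    \end{equation*}
    The last term is absorbed into the left side; this is where we need a bound that is linear in the number of halfspaces. We get $d'|I|\leq 2cm^{1+\eta}$, and so the added sets have total size at most $nd=O(m^{5\eta}|I|\cdot m^\eta d')=O(m^{1+7\eta})$. This proves the claim.

    \medskip

    After $J$ stages every residue has at most $1/\rho$ points. We add all singletons to $\cC$ and take $K=K_J+\lceil 1/\rho\rceil$. Every member of $\cC$ has at most $k$ points, and the total size is $O(m^{1+\epsilon})$ by Claim~\ref{claim_stage}. Finally, $\cH$ can be listed in polynomial time and $\cC$ always has $O(m^4)$ members. So each step can be carried out in polynomial time by trying all subfamilies of size at most $K(b_j,\tau)$. The functions $w_i$ are used only in the analysis.
\end{proof}

\section{Nearest neighbors and spanning trees in three dimensions}\label{sec_postoffice}

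Theorem~\ref{cover} does not say how to find the sets that cover a given halfspace without a large table. We therefore apply it only to a small auxiliary point set, for which the table is affordable, and recurse. The auxiliary set comes from the partition theorem of Matou\v{s}ek~\cite{partition}, which we state for $\R^4$ with the simplices closed and clipped to a large box.

\begin{theorem}[Matou\v{s}ek]\label{partition}
    Let $S\subset\R^4$ be a finite set, and let $2\leq N<|S|$. Then $S$ can be partitioned into at most $N$ nonempty classes of size at most $4|S|/N$, each enclosed in a convex polytope with $O(1)$ vertices, so that for every hyperplane only $O(N^{3/4})$ of these polytopes have points strictly on both sides of it. For any fixed $\eta>0$, such a partition can be computed in $O(|S|^{1+\eta})$ time.
\end{theorem}

We also use point location~\cite{DL}: an arrangement of $M$ hyperplanes in fixed dimension can be preprocessed in time polynomial in $M$ so that the face containing a query point is found in $O(\log M)$ time.

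\begin{proof}[Proof of Theorem~\ref{postoffice}]
    Put $\eta=\epsilon/11$, and let $K$ be the constant of Theorem~\ref{cover} for the exponent $\eta$. Let $N=\lceil n^\zeta\rceil$, where the constant $\zeta>0$ will be fixed below. We may assume that $n$, and hence $N$, is large. We build a rooted tree in which each node holds a nonempty subset $S$ of the input, with the whole input at the root.

    \medskip

    \noindent\textbf{Construction}: If $|S|\leq N$, the node is a leaf. We call all its points \textit{representatives} and put $V=\emptyset$. Otherwise, apply Theorem~\ref{partition} to $S$, choose one representative from each class, and let $V$ be the list of vertices of all the polytopes. A vertex is listed once for each polytope to which it belongs, so $|V|=O(N)$.

    For a linear function $f$, let $q_f$ be a representative minimizing $f$, and put
    \begin{equation*}
        V_f=\{a\in V:f(a)<f(q_f)\}.
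    \end{equation*}
    If $V_f$ is nonempty, it is cut off by the halfspace $\{f\leq t\}$ for $t$ slightly less than $f(q_f)$. A polytope with a vertex in $V_f$ has this vertex strictly on one side of $\{f=t\}$ and its representative strictly on the other. Hence $|V_f|\leq k$ for some $k=O(N^{3/4})$ independent of $f$.

    At an internal node, apply Theorem~\ref{cover} to $V$ and $k$. For each nonempty $U\in\cC$, create a child holding the union $S_U$ of the classes to which the entries of $U$ belong. Then $|S_U|\leq 4|U||S|/N$, so for large $N$,
    \begin{equation}\label{eq:children}
        |S_U|\leq N^{-1/5}|S|\qquad\text{and}\qquad\sum_{U\in\cC}|S_U|\leq N^{2\eta}|S|.
    \end{equation}

    At every node, consider the $O(N^2)$ hyperplanes $\{f:f(a)=f(b)\}$ in the space of linear functions, where $a\neq b$ range over $V$ and the representatives. On each face of their arrangement, $q_f$ and $V_f$ can be taken to be constant. Build a point location structure for this arrangement. With each face, store $q_f$ and pointers to at most $K$ children whose sets $U$ cover $V_f$.

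    \medskip

    \noindent\textbf{Queries}: Given $f$, start at the root. At each visited node, locate $f$, record $q_f$, and visit the stored children. Return the best recorded point.

    We show by induction from the leaves that a visit to a node records a minimizer of $f$ on its set $S$, at the node or below it. If $q_f$ is a minimizer, as it is at a leaf, there is nothing to prove. Otherwise a minimizer $p$ has $f(p)<f(q_f)$. The polytope of its class then has a vertex in $V_f$, so $p$ belongs to a visited child, and the induction hypothesis applies.

    By \eqref{eq:children}, the depth of the tree is at most $5\log n/\log N\leq 5/\zeta$. A query therefore visits a bounded number of nodes and spends $O(\log n)$ time at each.

    \medskip

    \noindent\textbf{Preprocessing time and space}: By \eqref{eq:children} and the bound on the depth, the sets on any one level have total size at most
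    \begin{equation*}
        n\cdot\left(N^{2\eta}\right)^{5\log n/\log N}=n^{1+10\eta}.
    \end{equation*}
    The work at a node is $O(|S|^{1+\eta}+|S|N^{b})$ for an exponent $b\geq 1$ that depends on $\eta$ but not on $\zeta$. Choose $\zeta=\eta/b$. The work at a node is then $O(n^\eta|S|)$, so the total time and space are $O(n^{1+11\eta})=O(n^{1+\epsilon})$.

    \medskip

    Finally, for points in $\R^3$ we store the lifted points $(p,|p|^2)\in\R^4$. The nearest neighbor of $q$ minimizes $|p|^2-2\langle p,q\rangle$, which is a linear function of the lifted point. The farthest neighbor minimizes its negative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mst}]
    Given at most $n$ red and $n$ blue points in $\R^3$, preprocess the red points by Theorem~\ref{postoffice} and query every blue point. This finds a closest red-blue pair in time $T(n)=O(n^{1+\epsilon/2})$. Agarwal, Edelsbrunner, Schwarzkopf, and Welzl~\cite{AESW} proved that if this problem can be solved in time $T(n)$ in $\R^d$, then a Euclidean minimum spanning tree of $n$ points in $\R^d$ can be computed in time $O(T(n)\log^dn)$.
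\end{proof}

\section{Biclique-free point-halfspace arrangements}\label{sec_zarankiewicz}

For Theorem~\ref{zarankiewicz}, we only need to observe that a large halfspace can overlap substantially with few others.

\begin{proof}[Proof of Theorem~\ref{zarankiewicz}]
    Let $c$ be the constant of Theorem~\ref{threshold} for the exponent $\epsilon/2$. The halfspaces containing fewer than $8cs$ points contribute $O(n)$ incidences. The others fall into $O(\log m)$ classes, where the members of a class contain between $d$ and $2d$ points for some $d\geq 8cs$.

    Fix a class and put $\Delta=d/(2c)\geq 4s$. Suppose that a member $F$ shares more than $\Delta$ points with each of $M$ other members. Counting the $s$-subsets of the points in $F$ gives
    \begin{equation*}
        M\binom{\lceil\Delta\rceil}{s}\leq t\binom{\lfloor 2d\rfloor}{s},
    \end{equation*}
    so $M=O(1)$. Hence the class has a subfamily $\cF$, containing a constant fraction of its members, in which any two share at most $\Delta$ points. Apply Theorem~\ref{threshold} to $\cF$ with $w_F$ the indicator function of $F$. This gives $d|\cF|\leq cm^{1+\epsilon/2}+d|\cF|/2$. So each class has $O(m^{1+\epsilon/2})$ incidences, and we sum over the classes.
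\end{proof}

\section{Remarks}\label{sec_remark}

We record two limits of our method and two questions that remain.

\begin{remark}
    The factor $m^\epsilon$ cannot be deleted from Theorems~\ref{threshold} and~\ref{zarankiewicz}. For even $k\geq 4$, Ziegler~\cite{ziegler} constructed a polytope combinatorially equivalent to a product of $k$ many $k$-gons, together with a projection to $\R^4$ that preserves all $k^k$ vertices and all $k^k$ polygonal faces that are copies of a factor. Each such face is cut off by a closed halfspace, and any two of them share at most one vertex. This gives $m$ points and $m$ halfspaces with a $K_{2,2}$-free incidence graph and $\Omega(m\log m/\log\log m)$ incidences.
\end{remark}

Our constants grow very quickly as $\epsilon\to 0$, so the algorithms are not practical and the proofs give no polylogarithmic bounds.

\begin{problem}
    Can the factors $n^\epsilon$ and $m^\epsilon$ in Theorems~\ref{postoffice}, \ref{mst}, and~\ref{zarankiewicz} be replaced by polylogarithmic factors, if polylogarithmic query time is allowed in Theorem~\ref{postoffice}?
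\end{problem}

\begin{remark}
    Theorem~\ref{threshold} is false in $\R^5$, where $n$ points and $n$ halfspaces can have a $K_{2,2}$-free incidence graph with $\Omega(n^{4/3})$ edges~\cite{CH}. In the same dimension, Erickson~\cite{erickson} proved an $\Omega(n^{4/3})$ lower bound for answering $n$ halfspace emptiness queries in a restricted model of computation. Our proof depends on the dimension through \eqref{eq:identity} and Lemma~\ref{path}, where eliminating $h$ and $z$ leaves functions on a plane.
\end{remark}

Nearest neighbor queries in $\R^4$ lift to $\R^5$, so our argument does not reach them.

\begin{problem}
    Can a Euclidean minimum spanning tree of $n$ arbitrary points in $\R^4$ be computed in time $O(n^{4/3-c})$ for some constant $c>0$?
\end{problem}

\end{document}
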